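# ON THE FIRST ORDER THEORY OF MICRO-SUPPORTED GROUPS

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We show that every finitely generated group with a faithful, micro-supported and topologically transitive action is bi-interpretable with arithmetic expanded by its word problem. We then determine when such a group is characterised, among finitely generated groups, by its theory or by one sentence. One sentence suffices for all recursively presented groups of this kind. The proof transports Tressl's weak monadic method for topological lattices to a generic orbit of the action.

## Contents

1. Introduction
2. Supports and generic orbits
3. Finite relations on an orbit
4. Defining finiteness
5. Arithmetic and words
6. Finitely generated models
7. Thompson groups, full groups and simple groups
8. Earlier work

## 1. INTRODUCTION

An action of a group by homeomorphisms of a nonempty Hausdorff space is *micro-supported* (or *locally moving*) if for every nonempty open set $U$ some group element moves a point of $U$ and fixes all points outside $U$. It is *topologically transitive* if for all nonempty open sets $U,U'$ some translate of $U$ meets $U'$. Let $\mathcal M_k$ be the class of groups that can be generated by $k$ elements and have a faithful action with both properties, and let $\mathcal M=\bigcup_k\mathcal M_k$. This class contains:

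- Thompson's groups $F,T,V$ and their relatives due to Higman and Brin.
- Finitely generated weakly branch groups, acting on the boundary of a rooted tree.
- Commutator subgroups of topological full groups of infinite minimal subshifts.
- Finitely generated locally approximating groups of homeomorphisms of compact connected manifolds, in the sense of [KobNue2026].

Transitivity is automatic for simple groups and for just infinite groups, because two disjoint nonempty invariant open sets would support nontrivial normal subgroups with trivial intersection.

An infinite finitely generated group $G$ is *first order rigid* [AvLuMe2019] if every finitely generated group elementarily equivalent to $G$ is isomorphic to $G$. It is *quasi-finitely axiomatisable*, or *QFA* [Nies2007], if a single sentence suffices for this. Which groups in $\mathcal M$ have these properties, and which are bi-interpretable with arithmetic? Positive answers are known for $F$ and $T$ [Lasser2014] and, under further hypotheses, for locally approximating groups [KobNue2026]. Both works use the topology of a manifold. To my knowledge the problem was open for the general class, and also for each of the first three families above.

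We solve it for all of $\mathcal M$. Call $Z\subseteq\mathbb N$ an *arithmetical singleton* if it is the only set that satisfies some first order sentence about $(\mathbb N,+,\cdot,Z)$.

**(A)** Every $G\in\mathcal M$ interprets $(\mathbb N,+,\cdot)$ without parameters and defines membership in its finitely generated subgroups. It is bi-interpretable with $(\mathbb N,+,\cdot)$ expanded by its word problem (5.1, 5.2).

**(B)** A group in $\mathcal M$ is QFA if and only if its word problem is an arithmetical singleton. In particular, every recursively presented group in $\mathcal M$ is QFA (6.4).

**(C)** A group in $\mathcal M$ is first order rigid if and only if it is a prime model of its theory. Otherwise its theory has $2^{\aleph_0}$ non-isomorphic finitely generated models. Both cases occur (6.3, 7.1, 7.4).

As an application we get an analogue of the Boone–Higman theorem: a finitely generated group embeds in a simple QFA group if and only if its word problem is hyperarithmetical (7.3).

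The strategy is that of [Tressl2017]. There a lattice of closed sets is shown to interpret the weak monadic second order structure $W(M)$ of some structure $M$, that is, $M$ together with its finite subsets. Arithmetic then follows from a definition of "equal size" and a coding of finite sets of numbers. We use the lattice of supports, which is accessible by a theorem of Rubin. In our generality it has no atoms and no useful notion of connected component. So in section 2 we adjoin a generic orbit, and show that no new relation on the group becomes definable. In sections 3 and 4 the connected graph drawn on this orbit by the generators takes over the role of connectedness of the space. Sections 5 and 6 contain the main theorems, section 7 applies them, and section 8 compares them with the literature.

Throughout, $\mathbb N=\{0,1,2,\dots\}$ and "definable" means definable without parameters. For model theory we refer to [Hodges1993], and for Baire category to [Kechri1995].

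## 2. SUPPORTS AND GENERIC ORBITS

**2.1. Notation.** In this section $G$ acts faithfully on a Hausdorff space $X$ and the action is micro-supported. The set $\operatorname{supp}(g)=\{x\mid gx\ne x\}$ is open, and $\sigma(g)$ denotes the interior of its closure. We put $G[U]=\{g\mid \operatorname{supp}(g)\subseteq U\}$. Every nonempty regular open set contains $\sigma(h)$ for some $h\neq1$.

**2.2. Theorem** (Rubin). *There is a formula $y\sqsubseteq z$ in the language of groups such that for every action as in 2.1 and all $f,g\in G$,*
$$G\models f\sqsubseteq g\iff\sigma(f)\subseteq\sigma(g).$$

This is part of Rubin's expressibility theorem; see [Rubin1996] or [KimKob2021, Section 3.6]. It follows that $\sigma(f)\cap\sigma(g)=\emptyset$ is expressed by the formula $f\perp g$ saying that no $h\ne1$ satisfies both $h\sqsubseteq f$ and $h\sqsubseteq g$.

The next two lemmas are standard, and we include their proofs.

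**2.3. Lemma.** *If $G$ is countable, then it has a faithful micro-supported action on a compact, metrisable, zero-dimensional space in which the closure of every support is open. This action is topologically transitive if the given one is.*

*Proof.* Let $B$ be the Boolean algebra of regular open subsets of $X$ generated by the sets $\sigma(g)$. It is countable and $G$-invariant. Let $Y$ be its Stone space, and write $[b]$ for the clopen set given by $b\in B$.

Take $g\in G$. If $b\cap\sigma(g)=\emptyset$, then $g$ fixes every member of $B$ below $b$, so it fixes $[b]$ pointwise. If $\emptyset\ne b\subseteq\sigma(g)$, then $b$ contains a nonempty open set $U$ with $gU\cap U=\emptyset$. For $1\neq h\in G[U]$ we get $\sigma(h)\subseteq b$ and $g\sigma(h)\cap\sigma(h)=\emptyset$, so $g$ moves points of $[b]$.

Thus the closure of the support of $g$ in $Y$ is $[\sigma(g)]$. This shows that the action on $Y$ is faithful and micro-supported. Transitivity is inherited because $gb\cap b'\neq\emptyset$ implies $g[b]\cap[b']\ne\emptyset$. □

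**2.4. Lemma.** *For every nonempty open set $U$ and every $n\in\mathbb N$ there are $a\in G[U]$ and $y\in U$ such that $y,ay,\dots,a^ny$ are distinct.*

*Proof.* We use induction, the case $n=0$ being trivial. Given $a,y$ for $n$, choose an open neighbourhood $O\subseteq U$ of $y$ such that $O,aO,\dots,a^nO$ are pairwise disjoint. If $a^{n+1}$ moves some $z\in O$, then $a,z$ work for $n+1$.

Otherwise take $h\in G[O]$ moving some $z\in O$, and put $b=ah$. Then $b^jz=a^jhz$ for $1\le j\le n+1$. In particular $b^{n+1}z=hz\in O\setminus\{z\}$, so $b,z$ work for $n+1$. □

**2.5. Definition.** A point $x\in X$ is **flexible** if for every open neighbourhood $U$ of $x$ and every $n$ there is $a\in G[U]$ such that $x,ax,\dots,a^nx$ are distinct. The orbit of a flexible point is infinite and consists of flexible points.

For any $x\in X$ let $\mathcal A_x$ be the two-sorted structure consisting of the group $G$, the set $Gx$ and the action map. The point $x$ is not named in $\mathcal A_x$.

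**2.6. Proposition.** *Let $\varphi(\bar y)$ be a formula of the two-sorted language whose free variables are of the group sort. One can compute from it a formula $\varphi^*(\bar y)$ of the language of groups such that the following hold for every countable group $G$ with an action as in the conclusion of 2.3.*

(i) *The set of flexible points is comeagre.*

(ii) *$G\models\varphi^*(\bar g)$ if and only if $\{x\mid\mathcal A_x\models\varphi(\bar g)\}$ is comeagre.*

(iii) *If the action is topologically transitive, then for comeagre many $x$ the orbit $Gx$ is dense and, for all $\varphi$ and $\bar g$,*
$$\mathcal A_x\models\varphi(\bar g)\iff G\models\varphi^*(\bar g).$$

*Proof.* (i) Fix a clopen set $U$ and a number $n$. Consider the set of those $y\in U$ for which $y,ay,\dots,a^ny$ are distinct for some $a\in G[U]$. It is open, and by 2.4 it is dense in $U$. Hence its union with $X\setminus U$ is dense and open. Every point in the intersection of these countably many sets is flexible.

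(ii) We use the usual forcing translation of Baire category. Identify $Gx$ with the set of cosets of the stabiliser $G_x$. This interprets $\mathcal A_x$ in $(G,G_x)$, uniformly in $x$. So it is enough to treat formulas $\psi(\bar y)$ in the language of groups with a unary predicate $P$ for $G_x$. The set
$$\|\psi(\bar g)\|=\{x\in X\mid (G,G_x)\models\psi(\bar g)\}$$
is Borel, because $G$ is countable. By induction we construct group formulas $\psi^\circ(u,\bar y)$ such that for all $u\ne1$,
$$G\models\psi^\circ(u,\bar g)\iff \|\psi(\bar g)\|\text{ is comeagre in }\sigma(u).$$

- An equation is translated by itself.
- The formula $P(t)$, for a term $t$, is translated by $u\perp t$. This is correct because the fixed point set of $t$ differs from $X\setminus\sigma(t)$ by a nowhere dense set.
- The translation commutes with $\wedge$ and $\forall$, since countable intersections of comeagre sets are comeagre.
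- The formula $\neg\psi$ is translated by $\forall v\,(v\ne1\wedge v\sqsubseteq u\to\neg\psi^\circ(v,\bar y))$. Indeed, a Borel set is non-meagre in $\sigma(u)$ if and only if it is comeagre in some nonempty open subset of $\sigma(u)$, and this subset can be shrunk to one of the form $\sigma(v)$.

By the same fact, $\|\psi(\bar g)\|$ is comeagre in $X$ if and only if $G\models\forall u\,(u\neq1\to\psi^\circ(u,\bar g))$. This is the required formula.

(iii) The structure $\mathcal A_x$ depends only on the orbit of $x$. Hence $\{x\mid\mathcal A_x\models\varphi(\bar g)\}$ is an invariant Borel set, and by the topological zero-one law [Kechri1995, 8.46] it is meagre or comeagre. By (ii), the equivalence in (iii) holds on a comeagre set for each of the countably many pairs $(\varphi,\bar g)$. Finally, the saturation of each nonempty clopen set is dense and open, so comeagre many points have a dense orbit. □

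## 3. FINITE RELATIONS ON AN ORBIT

**3.1. Outline.** In this section and the next, $G$ is generated by $k$ elements and acts on a Hausdorff space, $x$ is a flexible point and $\Omega=Gx$. We work in $\mathcal A_x$. All formulas will depend only on $k$ and on the arities mentioned.

A *definable family* consists of the sets defined by a fixed formula as its parameters vary. We may quantify over the members of such a family. Our aim here is to find definable families that contain all finite relations on $\Omega$. They may have infinite members too, which will be removed in section 4.

For $g\in G$ put $\operatorname{mov}(g)=\Omega\cap\operatorname{supp}(g)$. For a $k$-tuple $\bar t$ from $G$, let $\Gamma(\bar t)$ be the graph on $\Omega$ with an edge labelled $i$ from $\eta$ to $t_i\eta$, for all $\eta$ and $i$. Paths may traverse edges in either direction. This graph is locally finite, and it is connected if $\bar t$ generates $G$.

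**3.2. Copies of a small element.** Let $K\subseteq\Omega$ be finite, let $o\in\Omega$, and suppose $g_vo=v$ for all $v\in K$. Choose an open neighbourhood $U$ of $o$ such that the sets $g_vU$ are pairwise disjoint. For $h\in G[U]$ and $L\subseteq K$ put
$$h_L=\prod_{v\in L}g_vhg_v^{-1}.$$
The factors have disjoint supports. So $\operatorname{mov}(h_L)=\bigcup_{v\in L}g_v\operatorname{mov}(h)$, and for $v\in K$ and $y\in U\cap\Omega$ we have
$$g_vy\in\operatorname{mov}(h_L)\iff v\in L\text{ and }y\in\operatorname{mov}(h).\tag{$\dagger$}$$

**3.3. Proposition.** *There is a definable family $\mathcal D_1$ of subsets of $\Omega$ that contains all finite subsets.*

*Proof.* The parameters are a point $o\in\Omega$ and elements $t_1,\dots,t_k,e_1,\dots,e_k,f\in G$. Call $c\in G$ *admissible* if $o\in\operatorname{mov}(c)$ and, for all $i$ and all $\eta\in\operatorname{mov}(e_i)$,
$$\eta\in\operatorname{mov}(c)\iff t_i\eta\in\operatorname{mov}(c).$$
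The member of $\mathcal D_1$ with these parameters is
$$\operatorname{mov}(f)\cap\bigcap\{\operatorname{mov}(c)\mid c\text{ admissible}\}.$$

Let $F\subseteq\Omega$ be finite. Take a generating tuple $\bar t$, a finite subtree of $\Gamma(\bar t)$ whose vertex set $K$ contains $F$, and a vertex $o\in K$. Let $K_i$ be the set of $v\in K$ for which the edge labelled $i$ starting at $v$ belongs to the tree. As the tree has no cycles, there are elements $g_v$, for $v\in K$, with
$$g_o=1\quad\text{and}\quad g_{t_iv}=t_ig_v\ \text{ whenever }v\in K_i.$$
They satisfy $g_vo=v$. Choose $U$ as in 3.2 and, by flexibility, $h\in G[U]$ with $ho\neq o$. Put $e_i=h_{K_i}$ and $f=h_F$. By $(\dagger)$ we have $K\cap\operatorname{mov}(f)=F$, so it remains to prove the following.

<u>Claim.</u> The intersection of the sets $\operatorname{mov}(c)$, with $c$ admissible, is $K$.

*Proof of the claim.* Let $c$ be admissible. Since $K_i\subseteq\operatorname{mov}(e_i)$, every edge of the tree has both or neither of its ends in $\operatorname{mov}(c)$. As $o\in\operatorname{mov}(c)$, we get $K\subseteq\operatorname{mov}(c)$.

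Now let $\omega\in\Omega\setminus K$. Choose an open neighbourhood $U'\subseteq U$ of $o$ with $\omega\notin g_vU'$ for all $v\in K$. Take $h'\in G[U']$ moving $o$ and put $c=h'_K$. Then $c$ moves $o$ and fixes $\omega$. Every $\eta\in\operatorname{mov}(e_i)$ has the form $g_vy$ with $v\in K_i$ and $y\in U\cap\Omega$, and then $t_i\eta=g_{t_iv}y$. By $(\dagger)$, the conditions $\eta\in\operatorname{mov}(c)$ and $t_i\eta\in\operatorname{mov}(c)$ are both equivalent to $y\in\operatorname{mov}(h')$. So $c$ is admissible. □

To pass from sets to relations, we attach a finite set to each point and compare the sizes of these sets.¹

**3.4. Proposition.** *There is a definable family of binary relations on $\Omega$ that contains every equivalence relation on a finite subset of $\Omega$.*

*Proof.* The parameters are $F,C\in\mathcal D_1$ and $a\in G$. For $v\in\Omega$ put
$$\rho(v)=\bigcap\{D\in\mathcal D_1\mid v\in D\text{ and }aD\cap C\subseteq D\}.$$
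The relation with these parameters holds for $(v,w)$ if $v,w\in F$ and $g\rho(v)=\rho(w)$ for some $g\in G$.

Let an equivalence relation on a finite set $F$ be given. Number its classes $1,\dots,m$, and let $\ell(v)$ be the number of the class of $v$. Choose $o$, $g_v$ and $U$ as in 3.2 for the set $F$. By flexibility there is $b\in G[U]$ such that $o,bo,\dots,b^{m+1}o$ are distinct. Put $a=b_F$, so that $a^jv=g_vb^jo\in g_vU$ for all $v\in F$ and all $j$. Put
$$C_v=\{v,av,\dots,a^{\ell(v)}v\},\qquad C=\bigcup_{v\in F}C_v .$$

Every set $D$ in the definition of $\rho(v)$ contains $C_v$. The finite set $C_v$ is itself such a $D$, because $a^{\ell(v)+1}v$ lies in $g_vU\setminus C_v$ and hence outside $C$. So $\rho(v)=C_v$, which has $\ell(v)+1$ elements.

If $\ell(v)=\ell(w)$, then $g_wg_v^{-1}$ maps $C_v$ onto $C_w$. If $\ell(v)\neq\ell(w)$, no group element does, since the sizes differ. □

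**3.5. Corollary.** *For every $n\geq 2$ there is a definable family $\mathcal D_n$ of subsets of $\Omega^n$ that contains all finite subsets.*

*Proof.* Take the relations of the form
$$v_1,\dots,v_n\in F\ \text{ and }\ \exists p\in P\ \bigwedge_{j=1}^n E_j(v_j,p),$$
where $F,P\in\mathcal D_1$ and the $E_j$ belong to the family of 3.4.

Given a finite set $F$ and $R\subseteq F^n$, choose distinct points $p_r\in\Omega\setminus F$ for $r\in R$, and let $P$ be the set of these points. Let $E_j$ be the equivalence relation on $F\cup P$ with the classes $\{v\}\cup\{p_r\mid r_j=v\}$, for $v\in F$. These parameters define $R$. □

---
¹ This is our version of the coding of finite sets of integers in [Tressl2017, 2.7 and 3.3]. Translation by a group element replaces the system of disjoint arcs that witnesses equal size in [Tressl2017, 6.2].

## 4. DEFINING FINITENESS

The idea is that a set is finite if it embeds into every path between two suitably distant points.

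**4.1. Proposition.** *For every $n\ge1$, the property of a member of $\mathcal D_n$ to be finite is definable.*

*Proof.* Let $P\subseteq\Omega$ be the set of all coordinates of the elements of the given member. We have to express that $P$ is finite.

Let $\bar t$ be any $k$-tuple from $G$ and let $o,\omega\in\Omega$. Say that $Q\in\mathcal D_1$ *links $o$ to $\omega$ along $\bar t$* if $o\in Q$ and $\omega$ belongs to every $D\in\mathcal D_1$ that satisfies
$$o\in D\quad\text{and}\quad t_i^{\pm1}D\cap Q\subseteq D\ \text{ for all }i.$$
This is a first order condition, and it has two properties.

(a) The vertex set of a path from $o$ to $\omega$ in $\Gamma(\bar t)$ belongs to $\mathcal D_1$ and links $o$ to $\omega$.

(b) If a finite set $Q$ links $o$ to $\omega$, then their distance in $\Gamma(\bar t)$ is less than $|Q|$. To see this, take for $D$ the component of $o$ in the subgraph induced on $Q$.

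<u>Claim.</u> $P$ is finite if and only if the following holds.

$(*)$ For every $\bar t$ there are $o,\omega$ such that, whenever $Q\in\mathcal D_1$ links $o$ to $\omega$ along $\bar t$, some member of $\mathcal D_2$ is the graph of an injection $P\to Q$.

*Proof of the claim.* Suppose $P$ is finite and $\bar t$ is given. Since $\Gamma(\bar t)$ is infinite and locally finite, it has vertices $o,\omega$ whose distance, possibly infinite, exceeds $|P|$. By (b), every linking set $Q$ has at least $|P|$ elements. So there is an injection $P\to Q$. Its graph is finite and therefore belongs to $\mathcal D_2$.

Suppose $P$ is infinite, and let $\bar t$ generate $G$. By (a), any two points are linked by a finite set. Hence $(*)$ fails. □

**4.2. Corollary.** *In $\mathcal A_x$ we can quantify over the finite subsets of $\Omega^n$, for each $n$. The finite subsets of $\Omega$ modulo equal size form an interpreted copy of $(\mathbb N,+,\cdot)$. We can also quantify over finite sequences in $\Omega$, and the length and the $j$-th entry of a sequence are definable, with numbers taken from this copy.*

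*Proof.* The first statement follows from 3.3, 3.5 and 4.1. Equal size is witnessed by a finite binary relation that is a bijection. Addition is given by disjoint unions. Multiplication is witnessed by a finite ternary relation that is the graph of a bijection $P\times Q\to R$.

A sequence is represented by a finite set $I\subseteq\Omega$, a linear order on $I$ and a map $I\to\Omega$. The position of an element of $I$ is the size of the set of its predecessors. □

## 5. ARITHMETIC AND WORDS

For each $r\geq1$ fix a computable bijective enumeration $(w_n)_{n\in\mathbb N}$ of the words in the letters $z_1^{\pm1},\dots,z_r^{\pm1}$. The *word problem* of an $r$-tuple $\bar s$ in a group is
$$\operatorname{WP}(\bar s)=\{n\mid w_n(\bar s)=1\}.$$
Two generating $r$-tuples have the same word problem if and only if they correspond under an isomorphism of their groups.

For $G\in\mathcal M_k$ let
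$$N=\{(\bar t,g)\in G^{k+1}\mid g\in\langle\bar t\rangle\},$$
and let $\nu(\bar t,g)$ be the word length of $g$ with respect to $\bar t$. The map $\nu:N\to\mathbb N$ is onto, because $G$ is infinite and is generated by a $k$-tuple.

**5.1. Theorem.** *Let $G\in\mathcal M_k$.*

(i) *The set $N$ is definable in $G$, and so are the preimages under $\nu$ of equality and of the graphs of $+$ and $\cdot$. Hence $G$ interprets $(\mathbb N,+,\cdot)$ without parameters.*

(ii) *For every $r$, the relation $w_{\nu(p)}(g_1,\dots,g_r)=h$ between $p\in N$ and $g_1,\dots,g_r,h\in G$ is definable in $G$.*

*The formulas depend only on $k$ and $r$.*

*Proof.* Choose a topologically transitive action as in 2.3. By 2.6 there is a flexible point $x$ that satisfies the conclusion of 2.6(iii). Since $\Omega=Gx$ is dense, $G$ acts faithfully on $\Omega$.

We first work in $\mathcal A_x$, with the copy of $\mathbb N$ from 4.2. The length and the letters of $w_n$ are computable from $n$, and are therefore definable in $(\mathbb N,+,\cdot)$. For $\eta,\eta'\in\Omega$ we have $w_n(\bar g)\eta=\eta'$ if and only if there is a sequence
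$$\eta=\eta_0,\eta_1,\dots,\eta_l=\eta'$$
such that $l$ is the length of $w_n$ and each $\eta_j$ is obtained from $\eta_{j-1}$ by applying the value at $\bar g$ of the $j$-th letter from the right. By 4.2 this relation is definable. By faithfulness, $w_n(\bar g)=h$ is then defined by
$$\forall\eta\ \ w_n(\bar g)\eta=h\eta .$$

It follows that $N$ and the map $\nu$ are definable in $\mathcal A_x$. So all the sets in (i) and (ii) are definable in $\mathcal A_x$. They are subsets of Cartesian powers of $G$, and 2.6(iii) shows that they are definable in $G$. No step used formulas that depend on $G$ or on the action. □

**5.2. Corollary.** *Let $G\in\mathcal M_k$ be generated by the $k$-tuple $\bar s$.*

(i) *For every $r$, the relation $h\in\langle g_1,\dots,g_r\rangle$ is definable in $G$.*

(ii) *Every relation on $G$ that is definable in the weak monadic structure $W(G)$ is definable in $G$.*

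(iii) *$(G,\bar s)$ is bi-interpretable with $(\mathbb N,+,\cdot,\operatorname{WP}(\bar s))$.*

(iv) *$G$ is bi-interpretable, with parameters, with $(\mathbb N,+,\cdot)$ if and only if $\operatorname{WP}(\bar s)$ is arithmetical.*

*Proof.* (i) Quantify over $p$ in 5.1(ii).

(ii) By (i) we can quantify over generating $k$-tuples $\bar t$. Given $\bar t$, the finite subsets of $G$ are the images of the finite subsets of $\mathbb N$ under $n\mapsto w_n(\bar t)$. Finite subsets of $\mathbb N$ are coded by numbers.

(iii) Put $Z=\operatorname{WP}(\bar s)$. By 5.1, $(G,\bar s)$ interprets $(\mathbb N,+,\cdot,Z)$. Conversely, $(\mathbb N,+,\cdot,Z)$ interprets $(G,\bar s)$ through the map $n\mapsto w_n(\bar s)$.

One composite coordinate map is $p\mapsto w_{\nu(p)}(\bar s)$, which is definable in $(G,\bar s)$ by 5.1(ii). The other sends a tuple of numbers representing $(\bar t,g)\in N$ to $\nu(\bar t,g)$. It is partial computable relative to $Z$, hence definable in $(\mathbb N,+,\cdot,Z)$.

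(iv) If $Z$ is arithmetical, apply (iii). Conversely, suppose $G$ is interpretable in $(\mathbb N,+,\cdot)$. The evaluation of a word is a finite sequence of multiplications, which can be coded in arithmetic. So $Z$ is arithmetical. □

## 6. FINITELY GENERATED MODELS

We now apply the formulas of 5.1 in a group $H$ that is only assumed to be finitely generated. No action of $H$ and no bound on its number of generators is needed.²

**6.1. Definition of $\operatorname{Gen}(\bar t)$.** Fix $k$. The formula $\operatorname{Gen}(\bar t)$ says the following about a $k$-tuple $\bar t$ in a group $H$.

G1. The formulas of 5.1(i) interpret a structure $\mathcal N$ that is the non-negative part of a discretely ordered commutative ring.

G2. For every $g\in H$, the tuple $(\bar t,g)$ represents an element $\lambda(g)$ of $\mathcal N$. The map $\lambda:H\to\mathcal N$ is onto and satisfies $\lambda(1)=0$, $\lambda(g^{-1})=\lambda(g)$ and $\lambda(gh)\le\lambda(g)+\lambda(h)$.

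G3. The formula of 5.1(ii), with $r=k$ and $\bar g=\bar t$, defines a surjection $\varepsilon:\mathcal N\to H$. It satisfies $\varepsilon(n)=1$ if $w_n$ is empty, and $\varepsilon(m)=\varepsilon(n)t_i^{\pm1}$ if $w_m=w_nz_i^{\pm1}$.

The conditions on words in G3 are expressed by fixed formulas of arithmetic that define them in $\mathbb N$.

**6.2. Lemma.** *If $H$ is a finitely generated group and $H\models\operatorname{Gen}(\bar t)$, then $\mathcal N\cong\mathbb N$, we have $\varepsilon(n)=w_n(\bar t)$ for all $n$, and $\bar t$ generates $H$. In a group from $\mathcal M_k$, the formula $\operatorname{Gen}$ defines the set of generating $k$-tuples.*

*Proof.* Choose $c\geq1$ in $\mathcal N$ that bounds $\lambda$ on a finite generating set of $H$. By G2, every element of $\mathcal N$ is at most $nc$ for some standard $n$. Applied to $c\cdot c$, this gives $c\le n$ for some standard $n$. So every element of $\mathcal N$ is bounded by a standard number, and G1 gives $\mathcal N\cong\mathbb N$.

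Now G3 has its intended meaning, and induction on the length of $w_n$ gives $\varepsilon(n)=w_n(\bar t)$. As $\varepsilon$ is onto, $\bar t$ generates $H$. Conversely, generating $k$-tuples of groups from $\mathcal M_k$ satisfy G1–G3 by 5.1. □

**6.3. Theorem.** *Let $G\in\mathcal M_k$ be generated by the $k$-tuple $\bar s$. The following are equivalent.*

(i) *$G$ is first order rigid.*

(ii) *$G$ is a prime model of its theory.*

(iii) *The orbit of $\bar s$ under $\operatorname{Aut}(G)$ is definable in $G$.*

*If these conditions fail, then there are $2^{\aleph_0}$ pairwise non-isomorphic finitely generated groups elementarily equivalent to $G$.*

*Proof.* A countable structure is prime if and only if all its tuples have isolated types. Every tuple in $G$ consists of words in any given generating tuple. Hence (ii) holds if and only if some generating tuple has an isolated type, and then all of them do.

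Let $p$ be the type of $\bar s$. If $\bar t$ realises $p$ in a finitely generated group $H$, then $\bar t$ generates $H$ by 6.2, and $\operatorname{WP}(\bar t)=\operatorname{WP}(\bar s)$. So $(H,\bar t)\cong(G,\bar s)$.

For $H=G$ this says that the realisations of $p$ form the orbit of $\bar s$, which proves (ii)$\Leftrightarrow$(iii). An isolated type is realised in every model, so we also get (ii)$\Rightarrow$(i).

Now assume that (ii) fails. Let $Y$ be the compact metrisable space of complete $k$-types of the theory of $G$ that contain $\operatorname{Gen}$. By 6.2, the types of generating $k$-tuples of $G$ form a dense subset $Y_G$ of $Y$. None of them is isolated, so $Y$ is perfect. For each formula $\chi(\bar z,y)$, the set
$$\{q\in Y\mid \exists y\,\chi\notin q,\ \text{ or }\ \chi(\bar z,w(\bar z))\in q\text{ for some word }w\}$$
is open and contains $Y_G$. The intersection $Y_0$ of these countably many sets is a dense $G_\delta$, and so has cardinality $2^{\aleph_0}$.

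If $\bar t$ realises $q\in Y_0$ in some model, then $\langle\bar t\rangle$ is an elementary subgroup of that model by the Tarski–Vaught test. So every $q\in Y_0$ is realised in a finitely generated model. Each such model realises only countably many types. This proves the last assertion, and with it (i)$\Rightarrow$(ii). □

Every arithmetical set is an arithmetical singleton. Arithmetical singletons are also closed under Turing equivalence. Indeed, suppose $\theta$ characterises $Z$, and $Z'=\Phi^Z$ and $Z=\Psi^{Z'}$ for Turing functionals $\Phi,\Psi$. Then $Z'$ is the only set $Y$ for which $\Psi^Y$ is a set that satisfies $\theta$ and $\Phi^{\Psi^Y}=Y$. In particular, the condition in the next theorem does not depend on the generators.

**6.4. Theorem.** *A group $G\in\mathcal M$ is QFA if and only if its word problem is an arithmetical singleton. In this case $G$ is prime. In particular, every recursively presented group in $\mathcal M$ is QFA and prime.*

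*Proof.* Let $\bar s$ be a generating $k$-tuple. Suppose the sentence $\theta$ characterises $\operatorname{WP}(\bar s)$. Let $\theta^\sharp(\bar t)$ be its translation into the language of groups, where numbers range over $\mathcal N$ and the extra predicate is read as $\varepsilon(n)=1$. Then $G$ satisfies
$$\exists\bar t\ \bigl(\operatorname{Gen}(\bar t)\wedge\theta^\sharp(\bar t)\bigr).$$
By 6.2, any finitely generated model $H$ of this sentence has a generating $k$-tuple whose word problem satisfies $\theta$. That word problem is $\operatorname{WP}(\bar s)$, so $H\cong G$.

Conversely, suppose $\varphi$ witnesses that $G$ is QFA. Then $G$ is first order rigid. By 6.3 it is prime, and some formula $\psi$ defines the orbit of $\bar s$. Consider the following property of a set $Z\subseteq\mathbb N$:

> The words $w_n$ with $n\in Z$ are exactly those that represent elements of some normal subgroup $R$ of the free group $\mathbb F_k$ on $\bar z$, and $\mathbb F_k/R\models\varphi\wedge\psi(\bar z)$.

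This is expressed by a sentence about $(\mathbb N,+,\cdot,Z)$, and $\operatorname{WP}(\bar s)$ satisfies it. For any $Z$ that satisfies it we have $\mathbb F_k/R\cong G$, and the image of $\bar z$ lies in the orbit of $\bar s$. Hence $Z=\operatorname{WP}(\bar s)$.

Finally, the word problem of a recursively presented group is recursively enumerable, hence arithmetical. □

---
² The argument in 6.2 adapts Khelif's proof that finitely generated structures bi-interpretable with arithmetic are QFA; see [Khelif2007] and [Nies2007].

## 7. THOMPSON GROUPS, FULL GROUPS AND SIMPLE GROUPS

**7.1. Corollary.** *The following groups are bi-interpretable with $(\mathbb N,+,\cdot)$, QFA and prime.*

(i) *All finitely presented groups in $\mathcal M$. These include Thompson's group $V$, the Higman–Thompson groups, the Brin–Thompson groups $nV$, and all finitely presented simple groups with a faithful micro-supported action.*

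(ii) *All finitely generated weakly branch groups with solvable word problem.*

(iii) *The commutator subgroup of the topological full group of any infinite minimal $\mathbb Z$-subshift whose language is arithmetical.*

*Proof.* By 5.2 and 6.4 it suffices to see that these groups are in $\mathcal M$ and have arithmetical word problem. This is clear in (i). In (ii), level-transitivity makes the action on the boundary minimal, and the nontrivial rigid vertex stabilisers make it micro-supported.

The group in (iii) is finitely generated and simple by [Matui2006]. It is micro-supported because it contains 3-cycles of clopen sets inside every nonempty open set. Its elements are given by local rules that specify a power of the shift. A product of generators is trivial if and only if its composite rule is $0$ on all blocks of the language. So the word problem is computable from the language. □

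**7.2. Reminder on twisted Brin–Thompson groups.** Let $K$ be an infinite finitely generated group, acting on itself by translation. A *brick* in the Cantor cube $(\{0,1\}^{\mathbb N})^K$ is obtained by prescribing finite prefixes in finitely many coordinates.

Let $V(K)$ be the group of homeomorphisms of the cube that have the following form. The cube is partitioned into finitely many bricks. On each brick one deletes the prescribed prefixes, permutes the coordinates by an element of $K$, and inserts new prefixes. By [BelZar2022], $V(K)$ is finitely generated and simple, and it contains $K$.

Any two disjoint bricks are exchanged by an element that fixes all other points. Hence $V(K)\in\mathcal M$. Products and equality of elements can be computed from their finite descriptions, uniformly in the word problem of $K$. So the word problems of $K$ and $V(K)$ are Turing equivalent.

**7.3. Theorem.** *A finitely generated group embeds in a simple QFA group if and only if its word problem is hyperarithmetical.*

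*Proof.* QFA groups have hyperarithmetical word problem [MorNie2005], and this passes to finitely generated subgroups.

Conversely, let $K$ have hyperarithmetical word problem. Every hyperarithmetical set is computable from a $\Pi^0_2$ singleton $Z$, namely an $H$-set [Sacks1990, Chapter II]. Every Turing degree contains the word problem of a finitely generated group (see e.g. [Scott2024, Proposition 1.4.4]). Choose such a $Z$ for the word problem of $K$, and such a group $L$ for the degree of $Z$.

Then $V(K\times L\times\mathbb Z)$ is a simple group in $\mathcal M$ that contains $K$. Its word problem is Turing equivalent to $Z$, and hence is an arithmetical singleton. Now apply 6.4. □

**7.4. Proposition.** *Some simple groups in $\mathcal M$ are not first order rigid.*

*Proof.* Isomorphism on the space of infinite finitely generated marked groups is a countable Borel equivalence relation, and it is not smooth [ThoVel1999]. The map sending $K$ to the theory of $V(K)$ is Borel by 7.2, and it is constant on isomorphism classes.

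Suppose all $V(K)$ were first order rigid. Then this map would have countable fibres, since $K$ embeds in $V(K)$ and a countable group has only countably many finite tuples. So isomorphism would be contained in a smooth countable Borel equivalence relation. By the Lusin–Novikov theorem it would be smooth itself, a contradiction. □

7.5. *Remark.* Neither finite generation nor transitivity can be dropped from 5.1.

(i) By [KobNue2026, Theorem 1.7] there is a countable locally approximating group on the interval that does not interpret $(\mathbb N,+,\cdot)$, even with parameters.

(ii) The group $V\times V$ is finitely generated and acts on two Cantor sets with a faithful micro-supported action. By the Feferman–Vaught theorem, its parametrically definable subsets are finite unions of products $D\times D'$ with $D,D'\subseteq V$. If $g\in V$ has infinite order, then $\langle(g,g)\rangle$ is not of this form. So 5.2(i) fails.

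On the other hand, sections 3 and 4 did not use topological transitivity. By 4.2 and 2.6(i),(ii), true arithmetic is therefore many-one reducible to the theory of *every* finitely generated group with a faithful micro-supported action.

## 8. EARLIER WORK

The route from finite sets through equal size to arithmetic is taken from [Tressl2017], which sharpens work of Grzegorczyk and does not treat groups of homeomorphisms. In the lattices of that paper points are atoms, and finite sets are recognised geometrically. Here points are supplied by 2.6, and finite sets by 3.3 and 4.1.

Our access to supports is due to Rubin [Rubin1996]. As reported in [KobNue2026], Rubin also announced that every locally moving group on a regular Hausdorff space has an undecidable theory. We do not use this announcement. For branch and weakly branch groups, the structure graph was interpreted in the group by Wilson [Wilson2017] and Fariña-Asategui [Farina2025], respectively.

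Arithmetic was interpreted in $F$ by Bardakov and Tolstykh [BarTol2007], and in all the Thompson and Higman groups by Altınel and Muranov [AltMur2009]. Lasserre [Lasser2014] obtained bi-interpretability for $F$ and $T$.

The closest work is that of Koberda and de la Nuez González [KobNue2026]. They interpret arithmetic and define word evaluation in locally approximating groups on compact connected manifolds, with an additional "component selection" hypothesis in dimension one. From this they derive sufficient conditions for primality and for being QFA. The use of word evaluation for this purpose, and the form of 5.1, should be credited to them and to their predecessors.

Their interpretation also covers groups that are not finitely generated, which ours does not. For finitely generated groups, 5.1 removes the manifold, the approximation hypothesis and component selection. Moreover, 6.3 and 6.4 give conditions that are necessary as well as sufficient. Their Corollary 1.6 makes $G$, under their primality hypotheses, an elementary retract of any finitely presented $H\equiv G$. By 6.3, such an $H$ is isomorphic to $G$.

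Groups in which first order logic captures weak second order logic are called *rich* in [KhMySo2021], where it is shown that rich groups with an arithmetical multiplication table are QFA. The category argument in 6.3 is the usual one for omitting types. Descriptive set theory was used to produce elementarily equivalent, non-isomorphic finitely generated groups in [Osin2021] and [KhMiOs2026], and 7.4 follows that line of thought.

Two questions remain.

(1) Can the formulas of 5.1 be chosen independently of the number $k$ of generators?

(2) Is there a finitely presented group with a faithful micro-supported action that is not QFA? By 6.4, the action cannot be topologically transitive.
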